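\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rg}{\mathbf{g}}
\newcommand{\rf}{\mathbf{f}}

\title{\textbf{Trivariate asymptotics via random walks:\\ large genus maps with any number of faces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an asymptotic equivalent for the number of rooted maps with $v$ vertices, $f$ faces and genus $g$, valid as $g\to\infty$ uniformly in $v,f\geq1$. The case $f=1$ is the large genus enumeration of unicellular maps by Elvey Price, Fang, Louf and Wallner. The limit $v\to\infty$ gives the number of large genus triangulations of any size, and proves a conjecture of the same authors. The proof extends their random walk method from linear recurrences to a quadratic one.
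\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{multivariate asymptotic enumeration} of \emph{large genus maps}.

\emph{Maps} are graphs drawn on surfaces. They have three independent parameters: the number of vertices, the number of faces and the genus. For fixed genus, asymptotics in the first two parameters go back to Bender, Canfield and Richmond~\cite{BCR}. Much less is known when the genus grows. Unicellular (one-face) maps were counted in~\cite{ACCR} for genus proportional to the size $n$, and in~\cite{CKM} for genus $O(n^{1/3})$. For triangulations, Budzinski and Louf~\cite{BL} obtained an estimate up to a factor $e^{o(n)}$, and Gao~\cite{Gao} obtained an equivalent when $(n-2g)/\log n$ stays in a compact subset of $(0,2)$.

Recently, Elvey Price, Fang, Louf and Wallner~\cite{EFLW} found equivalents for unicellular maps in all regimes. They guess a formula, and check it by turning the Harer--Zagier recurrence~\cite{HZ} into a \emph{random walk}; see~\cite{BaL} for related work on one-part monotone Hurwitz numbers. Their method needs a linear recurrence, and the natural recurrences become quadratic as soon as several faces are allowed~\cite{GJ,CC}. For this reason the asymptotic number of triangulations is left as a conjecture in~\cite{EFLW}.

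In this article we remove the restriction on the number of faces. We prove a single formula for the number of maps by vertices, faces and genus, under the sole assumption that the genus tends to infinity. Unicellular maps and triangulations are two boundary cases of it. To our knowledge, no equivalent was known even when the three parameters are proportional.

The results are stated in Section~\ref{sec:main} and the strategy is described in Section~\ref{sec:ideas}. In Section~\ref{sec:guess} we guess the asymptotics of a weighted count of maps, and in Section~\ref{sec:walk} we check the guess with a random walk. Sections~\ref{sec:large} and~\ref{sec:bounded} extract coefficients in two regimes, Section~\ref{sec:proofs} completes the proofs, and Section~\ref{sec:conclusion} discusses related work. Technical estimates are proved in the appendices.

\section{Main results on large genus maps}\label{sec:main}

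A \emph{map} is a connected graph (loops and multiple edges allowed) embedded in a compact oriented surface so that all faces are discs, up to oriented homeomorphism. Our maps are \emph{rooted} at a corner. Let $M(v,f,g)$ be the number of maps with $v$ vertices, $f$ faces and genus $g$. They have $n=v+f+2g-2$ edges, and we set $m=n+2$. Define
\[
b_m=b_m(x,y)=(2m-3)\sum_{v+f+2g=m}M(v,f,g)\,x^vy^f .
\]
Then $b_1=0$, $b_2=xy$, and the \emph{Carrell--Chapuy recurrence}~\cite[Corollary~3]{CC} states that, for $m\geq3$,
\begin{equation}\label{eq:rec}
b_m=c_m\Big(4(x+y)b_{m-1}+(2m-5)(2m-6)b_{m-2}+6\sum_{k=2}^{m-2}b_kb_{m-k}\Big),\qquad c_m=\frac{2m-3}{2m-2}.
\end{equation}
The coefficient of $y^1$ is the Harer--Zagier recurrence. For $\alpha,\beta,t>0$, let
\[
T(\alpha,\beta)=\coth\frac\alpha2+\coth\frac\beta2-\coth\frac{\alpha+\beta}2,
\qquad S(t)=\frac{\sqrt{2\pi t}\,(t/e)^t}{\Gamma(t+1)} .
\]

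\begin{theorem}[Large genus maps by vertices and faces]\label{thm:main}
Let $v,f,g\geq1$ and $n=v+f+2g-2$. The function
\[
\Psi(\alpha,\beta)=(n+2)\log T(\alpha,\beta)+v\log\alpha+f\log\beta
\]
has a unique critical point $(\alpha,\beta)\in(0,\infty)^2$, and its Hessian $\Psi''$ at this point has positive determinant. As $g\to\infty$, uniformly in $v\geq1$ and $f\geq1$,
\begin{equation}\label{eq:main}
M(v,f,g)\sim\frac{(2n+1)!!}{8\pi\,v!\,f!}\cdot
\frac{\alpha^v\beta^f\,T(\alpha,\beta)^{n-1}}{\sinh\frac\alpha2\,\sinh\frac\beta2\,\sinh\frac{\alpha+\beta}2}\cdot
\frac{S(v/\alpha)\,S(f/\beta)}{\sqrt{\det\Psi''}} .
\end{equation}
\end{theorem}

\begin{corollary}[Fixed number of faces]\label{cor:fixed}
Fix $f\geq1$, and define $\alpha_0>0$ by $\alpha_0/\sinh\alpha_0=v/(n+2)$. As $g\to\infty$, uniformly in $v\geq1$,
\[
M(v,f,g)\sim\frac{(2n-1)!!}{v!}\cdot\frac{(\log g)^{f-1}}{(f-1)!}\cdot
\frac{\alpha_0^v\,\coth^{n+1}(\alpha_0/2)\,S(v/\alpha_0)}{\sqrt{2\pi n\,(\cosh\alpha_0-\alpha_0^{-1}\sinh\alpha_0)}} .
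\]
\end{corollary}

\begin{remark}[Unicellular maps]
For $f=1$ and $g\to\infty$, this one formula covers the three regimes $n-2g=\omega(\log n)$, $\Theta(\log n)$ and $o(\log n)$ of~\cite{EFLW}. The parameter $\lambda$ used there corresponds to $1/(4\cosh^2(\alpha_0/2))$. The main theorem of~\cite{EFLW} also includes the classical case of bounded genus, which we do not treat.
\end{remark}

Let $\tau(n,g)$ be the number of rooted triangulations of genus $g$ with $2n$ faces, and put
\[
\zeta(\beta)=\sinh\beta+4\tanh\frac\beta2,\qquad \Theta(\beta)=\sqrt{1+3/\sinh^2(\beta/2)} .
\]

\begin{theorem}[Large genus triangulations]\label{thm:tri}
Let $v=n+2-2g\geq1$, and let $\beta>0$ be the unique solution of $3\beta/\zeta(\beta)=v/(n+2)$. As $g\to\infty$, uniformly in $n\geq2g-1$,
\[
\tau(n,g)\sim\frac{\sqrt3}{\pi}\Big(\frac{6n}e\Big)^n\,\frac{\beta^v}{v!}\cdot
\frac{\Theta(\beta)^{n+1}\tanh(\beta/2)\,S(v/\beta)}{\sqrt{\zeta'(\beta)-\zeta(\beta)/\beta}} .
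\]
In particular, the conjecture in the final section of~\cite{EFLW} holds: if $\theta=g/n$ has a limit in $(0,\frac12)$ and $h\in(0,\frac14)$ solves $\theta=\frac12-\frac{3h}{(1+8h)\sqrt{1-4h}}\log\frac{1+\sqrt{1-4h}}{1-\sqrt{1-4h}}$, then
\begin{equation}\label{eq:conj}
\tau(n,g)\sim\frac{n^{2g-5/2}}{4(3\pi)^{3/2}}
\Big(\frac{6h/e}{(1+8h)\sqrt{1-4h}}\Big)^{2g}\,
\frac{(1-4h)(1+8h)^{(3n+5)/2}}{h^{n+3/2}\sqrt{(1-2\theta)(1-4h)^2-12\theta h}} .
\end{equation}
\end{theorem}

\section{Informal proof ideas: guess, check and extract}\label{sec:ideas}

We borrow from~\cite{EFLW} the plan of guessing a formula and checking it along a random walk. Three changes are needed.

\paragraph{Freezing the smaller factor.} We fix positive weights $x,y$, so that~\eqref{eq:rec} has a single index. In each product $b_kb_{m-k}$ we treat the factor with the smaller index as a coefficient. This gives a linear recurrence with long steps. A majorant series shows that its coefficients are close to their planar parts, which are explicit.

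\paragraph{Anchoring at infinity.} The walk moves towards small $m$, where the genus is small and the guess is wrong. We therefore fix the constant at the other end, $m\to\infty$, using characters of the symmetric group. To carry this information down, the walk must forget its starting point. This is ensured by a renewal theorem that is uniform in the weights.

\paragraph{Extracting coefficients.} The weighted asymptotics give a limit law for the genus and the number of faces of a random map. We upgrade it to a local limit theorem by finding pairs of paths of the walk that differ by one handle, or by one face.

\section{The guess}\label{sec:guess}

The symbols $\lesssim$, $\asymp$, $O(\cdot)$, $c$ and $C$ involve absolute positive constants unless we say otherwise.

\subsection{Planar maps}

Let $a_k$ be the genus $0$ part of $b_k$, and $d_k=b_k-a_k$. Let $P,Q$ be the series in $z$ without constant term such that
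\begin{equation}\label{eq:PQ}
P=xz+P^2+2PQ,\qquad Q=yz+Q^2+2PQ .
\end{equation}
Put $R=1-P-Q$ and $\Pi=PQR$, so that $xz=P(R-Q)$ and $yz=Q(R-P)$. The Jacobian of $(P,Q)\mapsto(xz,yz)$ is
\begin{equation}\label{eq:Delta}
\Delta=(2R-1)^2-4PQ=(1-2P)^2-4QR=(1-2Q)^2-4PR=1-4(x+y)z-12PQ .
\end{equation}
With a dot for $z\partial_z$, inverting the Jacobian matrix gives $\dot F/F=(1-2F+\Delta)/(2\Delta)$ for $F\in\{P,Q,R\}$. The classical formula for planar maps is $\sum M(v,f,0)(xz)^v(yz)^f=PQ(1-2P-2Q)$; see~\cite{Arq,BCR}. Applying $2z\partial_z-3$ to it, we find
\begin{equation}\label{eq:A}
A(z):=\sum_ka_kz^k=PQ,\qquad \dot A=PQ+\frac\Pi\Delta,\qquad \frac{\dot\Pi}\Pi=\frac{1+3\Delta}{2\Delta}.
\end{equation}
While $\Delta>0$ on $[0,z]$, continuity gives $2R-1>2\sqrt{PQ}$, so $P$ and $Q$ stay bounded. By Pringsheim's theorem and the implicit function theorem, the series converge up to the first positive zero $z_c$ of the decreasing function $\Delta$.

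\subsection{The numbers $\Omega_m$}

If $b_{m-k}/b_m\approx z^k$ and the smaller factors are planar, then~\eqref{eq:rec} becomes $\Delta(z)=4m^2z^2$. This motivates the following definitions. For real $m>0$, let $z=z(m)\in(0,z_c)$ be the unique solution of this equation. From now on $P,Q,R,\Pi,\Delta$ are evaluated at $z(m)$, and are thus functions of $(m,x,y)$. The numbers
\[
p_k=4(x+y)z\,\one_{k=1}+\Delta\,\one_{k=2}+12a_kz^k\qquad(k\geq1)
\]
form a probability distribution. By~\eqref{eq:A} its mean is $\mu=2\Delta-\dot\Delta=1+\Delta+12\Pi/\Delta$. We set
\[
\delta=\frac{2\Delta}\mu=-m\partial_m\log z\in(0,1),\qquad \eps=\delta(1-\delta),\qquad G=m\delta,\qquad N=m\eps .
\]
Define $\alpha,\beta>0$ by $\coth\frac\alpha2=(1-2Q)/\sqrt\Delta$ and $\coth\frac\beta2=(1-2P)/\sqrt\Delta$. The addition formula gives $\coth\frac{\alpha+\beta}2=(2R-1)/\sqrt\Delta$. Hence, by~\eqref{eq:Delta},
\begin{equation}\label{eq:sinh}
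\sinh^2\frac\alpha2=\frac\Delta{4PR},\quad \sinh^2\frac\beta2=\frac\Delta{4QR},\quad \sinh^2\frac{\alpha+\beta}2=\frac\Delta{4PQ},\quad T=\frac1{\sqrt\Delta},
\end{equation}
and it follows that
\begin{equation}\label{eq:grad}
-m\nabla\log T(\alpha,\beta)=(x,y).
\end{equation}
Our guess for $b_m$ is
\[
\Omega_m=\frac{S(x)S(y)}{\pi}\,Je^{\Phi},\qquad J=z\sqrt{\Pi/\mu},\qquad \Phi=m\log\frac{2mT(\alpha,\beta)}e+x\alpha+y\beta .
\]
By~\eqref{eq:grad}, we have $\partial_m\Phi=-\log z$, $\partial_x\Phi=\alpha$ and $\partial_y\Phi=\beta$. We write $H$ for the Hessian of $\Phi$ in the variables $(\log x,\log y)$, and
\[
\bar f=y\beta,\qquad \bar g=\tfrac12(m-x\alpha-y\beta),\qquad \sigma^2=\int_0^m\eps,\qquad \kappa=-y\partial_y\log z,\qquad U=1-2P .
\]
Integrals of this kind are taken in the variable $m$, with $x,y$ fixed.

Let $D_m=m\partial_m$, $D_y=y\partial_y$ and $D_0=x\partial_x+y\partial_y$. We call a positive function $F$ \emph{tame} if each nonempty word in these operators sends $\log F$ to a function that is bounded on $\{m>0,\ 0<y\leq2x\}$. A tame function changes by a bounded factor when $m,x,y$ do; we use this without further mention. The following lemma is proved in Appendix~\ref{app:facts}.

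\begin{lemma}\label{lem:facts}
The following hold uniformly for $m>0$ and $0<y\leq2x$.
\begin{enumerate}
\item[(i)] $z,P,Q,\Pi$ decrease with $m$, while $\Delta,\delta$ increase.
\item[(ii)] $Q\leq 2P$, \ $xz\asymp1-\Delta\asymp1-\delta\asymp P$, \ $yz\asymp QU$, \ $\mu\Delta\asymp U^2\asymp\Delta+Q$, \ $\kappa\asymp Q$, and $N\asymp\min(G,x)$. In particular $y\asymp mQU/\sqrt\Delta\geq mQ$.
\item[(iii)] $z,P,Q,R,U,\Delta,\mu,\delta,1-\delta,\kappa,\dot A$ are tame, and $D_y\log J=\frac12+O(Q/\Delta)$.
\item[(iv)] $2\bar g=\int_0^m\delta\asymp G$, \ $\bar f=\int_0^m\kappa\gtrsim mQ$, and $\sigma^2\gtrsim N$. For each nonempty word $D$ in $D_0,D_y$, we have $D\bar g=O(\sigma^2)$ and $D\bar f=O(\bar f)$.
\end{enumerate}
\end{lemma}

\section{The random walk}\label{sec:walk}

In this section $x\geq1$ and $0<y\leq2x$.

\subsection{Setup of the walk}

Write~\eqref{eq:rec} as $b_m=\sum_{k\leq m/2}w_{m,k}b_{m-k}$, where
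\[
w_{m,k}=c_m\big(4(x+y)\one_{k=1}+(2m-5)(2m-6)\one_{k=2}+(12-6\cdot\one_{k=m/2})\,b_k\big).
\]
Set $q_m=b_m/\Omega_m$ and $\rho_{m,k}=w_{m,k}\Omega_{m-k}/\Omega_m$, with $\rho_{m,k}=0$ for $k>m/2$. For $m\geq4$,
\begin{equation}\label{eq:q}
q_m=\sum_k\rho_{m,k}\,q_{m-k}.
\end{equation}
The walk $(X_t)_{t\geq0}$ jumps from $j$ to $j-k$ with probability proportional to $\rho_{j,k}$.

\subsection{Main result}

The check rests on three properties. The first says that the $\rho_{m,k}$ are nearly probabilities.

\begin{proposition}[Approximate probabilities]\label{prop:prob}
If $G$ is large enough, then
\[
\sum_k\rho_{m,k}=1+O\Big(\frac\mu{mG}\Big),\qquad
\sum_k(1+\delta k)\,|\rho_{m,k}-p_k|\lesssim\frac\mu m,\qquad
\sum_kke^{c\delta k}(\rho_{m,k}+p_k)\lesssim\mu .
\]
In particular $\sum_kk\rho_{m,k}=\mu(1+O(1/G))$ and $\sum_kk^2(\rho_{m,k}+p_k)\lesssim\mu/\delta$.
\end{proposition}

The second controls $q$ at both ends of the range.

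\begin{proposition}[End values]\label{prop:ends}
(a) Let $G_0$ be a large enough constant and $G(m_0)=G_0$. Then $q_j\leq C(G_0)$ for $m_0/2\leq j\leq m_0$. (b) For fixed $x,y$, we have $q_m\to1$ as $m\to\infty$.
\end{proposition}

The third concerns the renewal sequence defined by $\sum_ku_kw^k=(1-\sum_kp_kw^k)^{-1}$.

\begin{proposition}[Mixing]\label{prop:mix}
If $G$ is large enough, then $|\mu u_k-1|\lesssim1/(\eps k)$ for all $k\geq1$.
\end{proposition}

Propositions~\ref{prop:prob} and~\ref{prop:ends}(a) are proved in Appendix~\ref{app:prob}, and Proposition~\ref{prop:mix} in Appendix~\ref{app:mix}. Proposition~\ref{prop:ends}(b) is proved in Section~\ref{sec:bounded}, which is independent of the present section.

\begin{theorem}[Weighted enumeration]\label{thm:weighted}
If $N$ is large enough, then $b_m=\Omega_m\big(1+O(N^{-1/3})\big)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:weighted}}

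\paragraph{Step 1: $q$ is bounded.} Put $s_j=2-K/G(j)$, where $K$ is a constant. Since $\delta$ increases, $s_j-s_{j-k}\geq Kk/(jG(j))$. When $G(j)$ is large, Proposition~\ref{prop:prob} gives
\[
\sum_k\rho_{j,k}s_{j-k}\leq s_j+\big(2C-K/2\big)\frac{\mu(j)}{jG(j)} .
\]
Take $K=4C$, and then $G_0$ so large that $s_j\geq1$ for $j\geq m_0/2$. By Proposition~\ref{prop:ends}(a), \eqref{eq:q} and induction, $q_j\leq C(G_0)s_j\lesssim1$ for all $j\geq m_0/2$. For the rest of the proof we redefine $q_j=0$ for $j<m_0/2$, which preserves~\eqref{eq:q} above $m_0$.

\paragraph{Step 2: $q$ is locally almost constant.} Quantities without an argument are evaluated at $m$. Let $L=\lceil N^{1/3}/\eps\rceil$, so that $L\lesssim mN^{-2/3}$. The term $\Delta\one_{k=2}$ of $p_k$ satisfies $D_m\Delta=2\Delta(1-\delta)=\mu\eps$. The other terms decrease with $m$, and the total mass is constant. Hence $\sum_k|D_mp_k|\leq2\mu\eps$. Together with Proposition~\ref{prop:prob}, this gives, for $m-2L<i\leq m$,
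\[
q_i=\sum_{k<i-m+2L}p_kq_{i-k}+\xi_i+O(\mu\eps L/m),\qquad \xi_i:=\sum_{k\geq i-m+2L}p_kq_{i-k}.
\]
Solving this renewal equation, we get $q_j=\sum_{m-2L<i\leq j}u_{j-i}\big(\xi_i+O(\mu\eps L/m)\big)$.

We have $\sum_i\xi_i\lesssim\mu$. The second moment bound gives $\xi_i\lesssim\mu/(\delta L^2)$ for $i>m-3L/2$. It also gives $\sum_k\min(k,L)p_k\geq\mu/2$, so Wald's identity for the truncated steps yields $\sum_{k\leq2L}u_k\lesssim L/\mu$. By Proposition~\ref{prop:mix}, for $m-L\leq j\leq m$,
\[
q_j=\frac1\mu\sum_{m-2L<i\leq m-3L/2}\xi_i+O\Big(\frac1{\eps L}+\frac1{\delta L}+\frac{\eps L^2}m\Big).
\]
The main term does not depend on $j$. Thus $q_j=q_m+O(N^{-1/3})$ on $[m-L,m]$.

\paragraph{Step 3: coming down from infinity.} Start the walk at $m'>m$, and stop it at the first time $t_*$ such that $X_{t_*}\leq m$. From any $j>m$, the jump $k$ satisfies $\EE\min(k,L/2)\geq\mu(j)/2$, because $\delta(j)L\geq N^{1/3}$. If $\psi\geq0$ is nonincreasing, then $\min(k,L/2)\psi(j)\leq\int_{j-\min(k,L/2)}^j\psi$, and these intervals are disjoint along a path. Therefore
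\[
\EE\sum_{t<t_*}\mu(X_t)\psi(X_t)\leq2\int_{m-L/2}^\infty\psi .
\]
We use this twice. First, by~\eqref{eq:q} and Step~1, a jump from $j$ changes the expectation of $q$ by $O(\mu(j)/(jG(j)))$. The choice $\psi(j)=1/(jG(j))$ gives $q_{m'}=\EE\,q_{X_{t_*}}+O(1/G)$. Second, a jump from $j$ lands below $m-L$ with probability $O(\mu(j)\psi(j))$, where now $\psi(j)=\delta^{-1}(j-m+L)^{-2}$. Hence $\PP(X_{t_*}<m-L)\lesssim1/(\delta L)$.

By Step~2, $q_{m'}=q_m+O(N^{-1/3})$. We let $m'\to\infty$ and apply Proposition~\ref{prop:ends}(b). \qed

\section{The regime of large weights}\label{sec:large}

Here $y\leq x$. Pick a map with $m-2$ edges with probability proportional to $x^vy^f$. Let $\rg$ be its genus and $\rf$ its number of faces, and put $\chi_m=\EE\,e^{\ii\phi\rg+\ii\psi\rf}$ for $|\phi|,|\psi|\leq\pi$. Fix a large constant $G_1$, define $m_1$ by $G(m_1)=G_1$, and assume $x\geq G_1$. By Theorem~\ref{thm:weighted}, $q_j\asymp1$ for $j\geq m_1/4$.

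\begin{proposition}[Fourier bound]\label{prop:fourier}
For $m\geq m_1$, we have $|\chi_m|\lesssim\exp(-c\sigma^2\phi^2-c\bar f\psi^2)$.
\end{proposition}

Expand $w_{j,k}$ into monomials, and view each of them as a step from $j$ to $j-k$ that carries some genus and some faces. The \emph{vertex step} $4xc_j$ carries nothing. The \emph{face step} $4yc_j$ carries one face. The \emph{handle step} $(2j-5)(2j-6)c_j$ carries genus one. A \emph{splitting step} carries the genus and the faces of the corresponding monomial of $b_k$. Among the latter, the \emph{tree step} comes from the monomial that counts plane trees,
\begin{equation}\label{eq:tree}
t_k=(2k-3)\,\mathrm{Cat}_{k-2}\,x^{k-1}y\asymp y(4x)^{k-1}k^{-1/2}.
\end{equation}
Give a step of weight $w$ the probability $wb_{j-k}/b_j$. This defines a Markov chain. By~\eqref{eq:rec},
\begin{equation}\label{eq:chi}
\chi_j=\EE\big[e^{\ii\phi g'+\ii\psi f'}\chi_{j-K}\big],
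\end{equation}
where $K,g',f'$ are the length, the genus and the faces accumulated up to any stopping time.

\begin{lemma}[Switching]\label{lem:switch}
Let $m_2\geq m_1$, let $|\vartheta|\leq\pi$, and let $\gamma$ be tame with $\gamma\lesssim\delta$ on $[m_2,\infty)$. Suppose that for each integer $j\geq m_2$ there are $l\leq j/4$ and two disjoint sets of paths from $j$ to $j-l$, each of probability $\gtrsim l\mu(j)\gamma(j)$. Suppose that $e^{\ii\phi g'+\ii\psi f'}$ is constant on each set, and that the two values have ratio $e^{\ii\vartheta}$. Then $|\chi_m|\leq\exp(-c\vartheta^2\int_{m_2}^m\gamma)$ for $m\geq m_2$.
\end{lemma}

\begin{proof}
Let $\eta=c'\vartheta^2$ and $e_j=\exp(-\eta\int_{m_2}^{\max(j,m_2)}\gamma)$. We prove $|\chi_j|\leq e_j$ by induction; this is trivial for $j\leq m_2$. Stop the chain as soon as $K\geq l$. It makes at most $l$ steps and ends above $j/4$. Its transition probabilities are $O(\rho_{i,k})$, so Proposition~\ref{prop:prob} gives $\EE e^{tK}\leq(1+Ct\mu)^l$ for $0\leq t\leq c\delta$, with $\mu,\delta$ and $\gamma$ evaluated at $j$. Moreover $e_j\leq e_{j-K}\leq e_je^{C\eta\gamma K}$, and the hypothesis forces $l\mu\gamma\lesssim1$.

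In~\eqref{eq:chi} we group the two sets of paths, and use $|p+p'e^{\ii\vartheta}|\leq p+p'-c\min(p,p')\vartheta^2$. This yields $|\chi_j|\leq e_j(1+C\eta l\mu\gamma-c\vartheta^2l\mu\gamma)$, which is at most $e_j$ for $c'$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fourier}]
It suffices to prove the bounds in $\phi$ and in $\psi$ separately, and to take their geometric mean. For $l\leq j/4$ we have $b_{j-l}/b_j\asymp\exp\int_{j-l}^j\log z$. Since $z$ decreases, a path from $j$ to $j-l$ has probability $\gtrsim\prod wz(i)^k$, the product being over its steps $i\to i-k$. Factors $1+O(1/j)$ may be dropped from this product. So vertex, face, handle and tree steps count for $4xz$, $4yz$, $\Delta$ and $12t_kz^k$, evaluated at $i$. All the lengths $l$ below are $O(1/P+1/\Delta)=O(j/N)$, hence at most $j/4$.

\emph{The genus.} Take $\gamma=\eps$, so that $\mu\gamma\asymp\Delta P$. If $\Delta(j)\leq\frac12$, then $P\asymp1$. We take $l=2$, and compare one handle step with two vertex steps. If $\Delta(j)>\frac12$, we take $l=2r$ with $r=\lceil1/P\rceil$. Since $1-\Delta\asymp P$, the path made of $r$ handle steps has probability $\gtrsim1$. The $\binom{r+1}2$ paths made of $r-1$ handle steps and two vertex steps have total probability $\gtrsim r^2P^2\geq1$. Lemma~\ref{lem:switch} applies with $\vartheta=\phi$ and $m_2=m_1$. As $\int_0^{m_1}\eps\leq G_1$, we get $|\chi_m|\lesssim e^{-c\sigma^2\phi^2}$.

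\emph{The faces.} The ratio $Q/\Delta$ decreases from $\infty$ to $0$; let it equal $1$ at $m_*$. The case $m\leq2m_*$ needs a different argument and is treated in Appendix~\ref{app:faces}. Let $m>2m_*$, $m_2=\max(m_1,m_*)$ and $\gamma=Q$. For $j\geq m_2$ we have $\mu\asymp1$ and $U^2\asymp\delta\asymp\Delta\geq Q$.

If $\Delta(j)>\frac12$, we take $l=1$ and compare the vertex step with the face step. Otherwise we take $l=\lceil1/\Delta\rceil$. Then $4xz=1-U^2-8PQ$ is both $\gtrsim1$ and $\geq1-C\Delta$. Hence the path made of $l$ vertex steps has probability $\gtrsim1$. There are $\asymp l^2$ paths made of vertex steps and one tree step. By~\eqref{eq:tree} their total probability is $\gtrsim l^{3/2}yz\asymp lQ$. Lemma~\ref{lem:switch} gives $|\chi_m|\leq\exp\big(-c\psi^2(\bar f(m)-\bar f(m_2))\big)$.

At $m_2$ we have $y\asymp m_2Q$ and, by~\eqref{eq:sinh}, $\beta\lesssim\log(2\Delta/Q)$. If $m_2=m_1$, this gives $\bar f(m_2)\lesssim m_1\Delta\lesssim1$. If $m_2=m_*$, it gives $\bar f(m_2)\lesssim m_*Q\lesssim\bar f(2m_*)-\bar f(m_*)$. In both cases $\bar f(m)-\bar f(m_2)\geq c\bar f(m)-C$.
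\end{proof}

\begin{proposition}[Local limit theorem]\label{prop:llt}
Consider a sequence of triples $(m,x,y)$ with $y\leq x$, $x\to\infty$ and $G\to\infty$, along which $\bar f$ either tends to infinity or is a constant integer. Then $H$ is eventually positive definite. If $\bar g$ and $\bar f$ are integers, then
\[
\PP(\rg=\bar g,\ \rf=\bar f)\sim\frac{S(\bar f)}{\pi\sqrt{\det H}} .
\]
\end{proposition}

\begin{proof}
We have $\sigma^2\gtrsim N\to\infty$, and
\[
\EE\,e^{s\rg+t\rf}=e^{sm/2}\,b_m(xe^{-s/2},ye^{t-s/2})/b_m(x,y).
\]
For the values of $(s,t)$ used below, the new weights satisfy the assumptions of Theorem~\ref{thm:weighted}, so $b_m$ may be replaced by $\Omega_m$. Put
\[
\Lambda(s,t)=sm/2+\Phi(m,xe^{-s/2},ye^{t-s/2})-\Phi(m,x,y).
\]
Its gradient is $(\bar g,\bar f)$ evaluated at the new weights. Its Hessian $\Sigma$ at the origin is congruent to $H$, and $\det\Sigma=\frac14\det H$. By Lemma~\ref{lem:facts}(iv), a derivative of $\Lambda$ of order $2$ or $3$ is $O(\sigma^2)$ if it involves $s$, and $O(\bar f)$ if it involves $t$. The logarithm of the prefactor $S(x)S(y)J$ has bounded gradient in $(s,t)$. We may pass to subsequences.

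\emph{The case $\bar f\to\infty$.} Rescale the coordinates by $\sigma$ and $\bar f^{1/2}$. The rescaled matrix $\Sigma$ is bounded, and we assume that it tends to $\Sigma_\infty$. By Taylor's formula, the Laplace transform of $\big((\rg-\bar g)/\sigma,(\rf-\bar f)/\bar f^{1/2}\big)$ tends to that of a centred Gaussian vector with covariance $\Sigma_\infty$. Hence the characteristic functions converge too. Proposition~\ref{prop:fourier} shows that $\Sigma_\infty$ is nondegenerate, and allows dominated convergence in the Fourier inversion formula. So the probability is equivalent to $1/(2\pi\sqrt{\det\Sigma})$, while $S(\bar f)\to1$.

\emph{The case $\bar f=f$ constant.} Now $Q/\Delta\lesssim f/G\to0$. By~\eqref{eq:sinh}, $\beta\to\infty$ and $D_y\beta=O(1)$; in particular $y\to0$. It follows that $\Lambda(0,t)\to f(e^t-1)$ and $\Sigma_{22}\to f$. When $y$ is multiplied by $e^t$, both $S(y)$ and $J$ are multiplied by $e^{t/2}+o(1)$, the latter by Lemma~\ref{lem:facts}(iii). The mixed derivatives of $\Lambda$ are $O(1)$. Therefore
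\[
\log\EE\,e^{s(\rg-\bar g)/\sigma+t\rf}=\frac{\Sigma_{11}}{2\sigma^2}s^2+t+f(e^t-1)+o(1).
\]
In the limit, $(\rg-\bar g)/\sigma$ is Gaussian and $\rf-1$ is an independent Poisson variable of mean $f$. As before, Proposition~\ref{prop:fourier} gives $\Sigma_{11}\asymp\sigma^2$, so that $\det\Sigma\sim f\Sigma_{11}$, and it justifies Fourier inversion. The probability is equivalent to
\[
\frac1{\sqrt{2\pi\Sigma_{11}}}\cdot\frac{e^{-f}f^{f-1}}{(f-1)!}=\frac{S(f)}{2\pi\sqrt{f\Sigma_{11}}}.\qedhere
\]
\end{proof}

\section{The regime of bounded weights}\label{sec:bounded}

For bounded weights the walk is nearly periodic. We use characters instead, in the manner of Gamburd~\cite{Gam} and Chmutov and Pittel~\cite{CP}. Recall that $n=m-2$.

\begin{lemma}\label{lem:char}
Fix $K>0$. Uniformly for complex $x,y$ with $|x|,|y|\leq K$,
\[
\frac{b_m(x,y)}{(2n-1)!!}=\frac{(2n)^{x+y}}{\Gamma(x)\Gamma(y)}+(-1)^n\frac{(2n)^{-x-y}}{\Gamma(-x)\Gamma(-y)}+O_K\big(n^{|x|+|y|-1/4}\big).
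\]
\end{lemma}

\begin{proof}
Constants may depend on $K$. Fix an involution $\iota\in\mathfrak S_{2n}$ without fixed points, let $\mathrm{cyc}$ count cycles, and put $Z_n=\frac1{2^nn!}\sum_{\omega\in\mathfrak S_{2n}}x^{\mathrm{cyc}(\omega)}y^{\mathrm{cyc}(\omega\iota)}$. With $M_n=b_{n+2}/(2n+1)$, the encoding of maps by permutations gives $\sum_nZ_nt^n=\exp\sum_{n\geq1}M_nt^n/(2n)$.

For $\lambda\vdash2n$, let $\mathrm{ch}_\lambda$ be the irreducible character and $s_\lambda(x)=\frac{\dim\lambda}{(2n)!}\prod_{(i,j)\in\lambda}(x+j-i)$. From $x^{\mathrm{cyc}(\omega)}=\sum_\lambda s_\lambda(x)\mathrm{ch}_\lambda(\omega)$ and orthogonality, we get
\[
\frac{Z_n}{(2n-1)!!}=\sum_\lambda s_\lambda(x)s_\lambda(y)\frac{\mathrm{ch}_\lambda(\iota)}{\dim\lambda},\qquad
\sum_\lambda|s_\lambda(x)|^2=\frac1{(2n)!}\sum_\omega|x|^{2\,\mathrm{cyc}(\omega)}\lesssim n^{K^2}.
\]
We use two known bounds. First, $|\mathrm{ch}_\lambda(\iota)|\lesssim n^{1/4}(\dim\lambda)^{1/2}$, by Fomin and Lulov~\cite{FL}. Second, for fixed $k$, we have $\dim\lambda\geq c(k)n^k$ whenever the first row and the first column of $\lambda$ have length at most $2n-k$; see~\cite[Proposition~4.2]{Gam}. For $k$ large, the Cauchy--Schwarz inequality shows that these partitions contribute $O(n^{-3})$.

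There are boundedly many other partitions, and for each of them $s_\lambda(x)=O(n^{|x|-1})$. Apart from the row and the column, they have dimension $\gtrsim n$, and contribute $O(n^{|x|+|y|-9/4})$. For the row and the column, $s_{(2n)}(x)=s_{(1^{2n})}(-x)=(2n)^{x-1}/\Gamma(x)+O(n^{|x|-2})$. This proves the stated estimate with $2n(2n+1)Z_n$ in place of $b_m$.

Finally, $2nZ_n-M_n=\sum_{k=1}^{n-1}M_kZ_{n-k}$ and $|M_k|\leq2kZ_k(|x|,|y|)$. Since $(2k-1)!!\,(2n-2k-1)!!\leq(2n-1)!!/\binom nk$, this sum is $O\big((2n-1)!!\,n^{|x|+|y|-2}\big)$, which is negligible.
\end{proof}

For bounded positive $x,y$ and $m\to\infty$, we have $2mz=1-(x+y)/m+O(m^{-2})$ and $\mu\to2$. Moreover $P$ and $e^{-\alpha}$ are $\frac x{2m}(1+O(1/m))$, while $Q$ and $e^{-\beta}$ are $\frac y{2m}(1+O(1/m))$. Stirling's formula gives
\begin{equation}\label{eq:Omegalim}
\Omega_m\sim(2n-1)!!\,\frac{(2n)^{x+y}}{\Gamma(x)\Gamma(y)} .
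\end{equation}
With Lemma~\ref{lem:char}, this proves Proposition~\ref{prop:ends}(b).

\begin{proposition}\label{prop:bounded}
Suppose that $m\to\infty$, that $y\leq x=O(1)$, and that $v=x\alpha$, $f=y\beta$ and $g=\bar g$ are integers. Then
\begin{equation}\label{eq:star}
(2m-3)M(v,f,g)\sim\frac{S(v)S(f)}{\pi\sqrt{\det H}}\cdot\frac{\Omega_m}{x^vy^f}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal L=\log(2n)$. Then $1\leq v=x(\mathcal L-\log x)+o(1)$. Hence $x\gtrsim1/\mathcal L$, and $x\mathcal L-v$ is both $O(1)$ and $o(v)$. Write the entire function $1/\Gamma(1+X)$ as $\sum_j\gamma_jX^j$. By dominated convergence,
\[
[X^v]\frac{(2n)^X}{\Gamma(X)}=\frac{\mathcal L^{v-1}}{(v-1)!}\sum_j\gamma_j\frac{(v-1)\cdots(v-j)}{\mathcal L^j}
\sim\frac{\mathcal L^{v-1}}{(v-1)!\,\Gamma(1+x)}\sim\frac{(2n)^x}{\Gamma(x)\,x^v}\cdot\frac{S(v)}{\sqrt{2\pi v}} .
\]
The same holds for $(y,f)$. As $v+f\equiv n\pmod2$, the two main terms of Lemma~\ref{lem:char} contribute equally. By Cauchy's estimate on the circles of radii $x$ and $y$, the relative contribution of the error term is $n^{-1/4}\mathcal L^{O(1)}$. Finally, $D_0$ and $D_y$ send $\alpha,\beta$ to bounded functions, by~\eqref{eq:sinh}. Thus $H_{11}=v+O(x)$, $H_{22}=f+O(y)$ and $H_{12}=O(y)$, so $\det H\sim vf$. We conclude with~\eqref{eq:Omegalim}.
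\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The critical point.} The function $\Phi-m\log m$ is homogeneous of degree one in $(m,x,y)$. We apply Proposition~\ref{prop:llt} to $(km,kx,ky)$ with $k\to\infty$, and use the symmetry in $x,y$. This shows that $H$ is positive definite everywhere. Also, $\Phi=-\int_0^m\log z$ and $1/z\geq\max(4x,4y,2m)$, so $\Phi\geq m\max(\log x,\log y,0)-C(m)$. Since $v,f>0$ and $v+f<m$, the function $\Phi-v\log x-f\log y$ is strictly convex and coercive in $(\log x,\log y)$. Hence there is a unique pair $(x,y)$ with $x\alpha=v$ and $y\beta=f$. By symmetry, $y\leq x$ if $f\leq v$.

By~\eqref{eq:grad}, these two equations say exactly that $\nabla\Psi(\alpha,\beta)=0$. For uniqueness, it remains to see that every $(\alpha,\beta)\in(0,\infty)^2$ comes from some $(x,y)$. Define $P,Q$ by $1-2Q=\coth(\alpha/2)/T$ and $1-2P=\coth(\beta/2)/T$. Then $P,Q>0$, $2R-1>0$ and $\Delta=T^{-2}$. Put $z=\sqrt\Delta/(2m)$, and define $x,y>0$ by~\eqref{eq:PQ}. The power series converge at $z$ to the least nonnegative solution of~\eqref{eq:PQ}. The midpoint of this solution and $(P,Q)$ lies in the region $1-2P-2Q>2\sqrt{PQ}$, where the Jacobian is nonzero. As the system is quadratic, the two solutions coincide.

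\emph{The estimate.} By duality we assume $f\leq v$. It suffices to treat sequences with $g\to\infty$, and we may pass to subsequences. Note that $G\asymp g$. If $x$ is bounded, then~\eqref{eq:star} holds by Proposition~\ref{prop:bounded}. If $x\to\infty$, then $2v\geq\int_0^m(1-\delta)\geq N\to\infty$, so $S(v)\to1$. In that case~\eqref{eq:star} follows from Theorem~\ref{thm:weighted} and Proposition~\ref{prop:llt}.

Let $\mathsf A$ be the Hessian of $m\log T$. Differentiating $(x,y)=2m(xz,yz)/\sqrt\Delta$ and the definitions of $\alpha,\beta$ gives the Jacobians
\[
\frac{\partial(x,y)}{\partial(xz,yz)}=\frac{2m^2\mu}{\Delta^2},\qquad
\frac{\partial(xz,yz)}{\partial(P,Q)}=\Delta,\qquad
\frac{\partial(\alpha,\beta)}{\partial(P,Q)}=\frac1\Pi .
\]
By~\eqref{eq:grad}, $\det\mathsf A=2m^2\mu\Pi/\Delta$ and $H=\operatorname{diag}(v,f)-\operatorname{diag}(x,y)\,\mathsf A^{-1}\operatorname{diag}(x,y)$. Since $\Psi''=\mathsf A-\operatorname{diag}(x^2/v,y^2/f)$, we obtain $\det H=vf\det\Psi''/\det\mathsf A$. In particular $\det\Psi''>0$. Using $e^vx^{-v}S(v)=\sqrt{2\pi v}\,\alpha^v/v!$ and $\sqrt2\,(2m/e)^m\sim2m\,(2n+1)!!$, we turn~\eqref{eq:star} into
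\[
M(v,f,g)\sim\frac{(2n+1)!!}{\pi\,v!\,f!}\;\alpha^v\beta^f\,\Pi\,T^{m}\,\frac{S(x)S(y)}{\sqrt{\det\Psi''}} .
\]
By~\eqref{eq:sinh}, $8\Pi T^3\sinh\frac\alpha2\sinh\frac\beta2\sinh\frac{\alpha+\beta}2=1$, and~\eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
For fixed $f$, both regimes above give $\beta\to\infty$, hence $y=f/\beta\to0$. Write
\[
T=(1+\eta)\coth\frac\alpha2,\qquad \eta=\frac{\tanh\frac\alpha2\,\sinh\frac\alpha2}{\sinh\frac\beta2\,\sinh\frac{\alpha+\beta}2},\qquad \Psi_0(\alpha)=m\log\coth\frac\alpha2+v\log\alpha .
\]
We have $\partial_\beta\eta\sim-\eta$ and $\partial_\beta^2\eta\sim\eta$. The derivatives of $\eta$ of order at most two with respect to $\log\alpha$ and $\beta$ are $O(\eta)$. The equations $\nabla\Psi=0$ therefore give $m\eta\sim y\to0$ and $m\alpha/\sinh\alpha=v+o(1)$. It follows that $\alpha-\alpha_0=o(\min(1,\alpha_0))$ and $\Psi_0(\alpha)=\Psi_0(\alpha_0)+o(1)$. Next,
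\[
\alpha_0^2\Psi_0''(\alpha_0)=v(\alpha_0\coth\alpha_0-1)\gtrsim1,
\]
so $\det\Psi''\sim y\,\Psi_0''(\alpha_0)$. Finally $m\eta\asymp m\min(1,\alpha)^2e^{-\beta}\asymp ge^{-\beta}$, whence $\beta\sim\log g$. We substitute these estimates into~\eqref{eq:main}, together with $S(y)\sim\sqrt{2\pi y}$ and $\beta\eta\sim f/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
We have $\zeta(0)=0$, $\zeta'(0)=3$ and $\zeta''=\sinh\beta\,(1-\cosh^{-4}\frac\beta2)>0$. Hence $\zeta'>\zeta/\beta$, and $3\beta/\zeta$ decreases from $1$ to $0$. One also checks that $\Theta'/\Theta=-3/\zeta$ and $\zeta=2\Theta^2\sinh^2\frac\beta2\tanh\frac\beta2$.

To keep the notation of Theorem~\ref{thm:main}, we compute $\tau(k,g)$. By duality it counts rooted cubic maps with $3k$ edges and $f=k+2-2g$ faces. Fix $f,g$ and let $v\to\infty$. Pruning the leaves of a map and erasing its vertices of degree two leaves one of finitely many \emph{kernels}; see~\cite{CMS,CKM}. Conversely, each edge of a kernel is replaced by a path with trees on both sides, whose series is $\frac12((1-4t)^{-1/2}-1)$. So $\sum_vM(v,f,g)t^n/(2n)$ is the sum, over kernels weighted by $1/|\mathrm{Aut}|$, of this series raised to the number of edges. Kernels have at most $3k$ edges, with equality exactly for the cubic ones, whose total weight is $\tau(k,g)/(6k)$. Thus
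\begin{equation}\label{eq:kernel}
M(v,f,g)\sim\frac{\tau(k,g)}{2\cdot8^k\,\Gamma(3k/2+1)}\,4^nn^{3k/2}\qquad(v\to\infty).
\end{equation}

We take the same limit in~\eqref{eq:main}. Near $\alpha=0$, the function $\alpha T/2=1+\alpha^2\Theta(\beta)^2/12+O(\alpha^3)$ is analytic. Put $\alpha=u/\sqrt m$ and $K=k+2$. Up to an additive constant, $\Psi$ converges locally, with its derivatives, to
\[
u^2\Theta(\beta)^2/12-K\log u+f\log\beta .
\]
This function has a critical point given by $u^2\Theta^2=6K$ and $3\beta/\zeta=f/K$. Its Hessian determinant there is $K^2\Xi/u^2$, where $\Xi=6(\zeta'-\zeta/\beta)/\zeta^2>0$. By the implicit function theorem, the unique critical point of $\Psi$ converges to this one. So, as $v\to\infty$, the right-hand side of~\eqref{eq:main} is equivalent to
\begin{equation}\label{eq:limit}
\frac{u^{1-k}e^{K/2}\,\beta^fS(f/\beta)}{4\pi^{3/2}\,f!\,\sinh^2(\beta/2)\,K\sqrt\Xi}\;4^nn^{3k/2}.
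\end{equation}
Theorem~\ref{thm:main} is uniform in $v$ and $f$. Hence the ratio of the constants in~\eqref{eq:kernel} and~\eqref{eq:limit} tends to $1$ as $g\to\infty$, uniformly in $f$. Stirling's formula for $\Gamma(3k/2+1)$ gives the first claim.

We return to the notation of the statement, and let $\theta$ have a limit in $(0,\frac12)$. The function $\Theta^n\beta^{n-2g}$ is stationary at the root of $3\beta/\zeta=1-2\theta$, which is within $O(1/n)$ of $\beta$. We may therefore use this root instead. With $h=1/(4\cosh^2\frac\beta2)$, we have
\begin{gather*}
\tanh\frac\beta2=\sqrt{1-4h},\qquad \Theta^2=\frac{1+8h}{1-4h},\qquad \zeta=\frac{(1+8h)\sqrt{1-4h}}{2h},\\
(1-2\theta)(\zeta'-\zeta/\beta)=\frac{(1-2\theta)(1-4h)^2-12\theta h}{2h}.
\end{gather*}
So $3\beta/\zeta=1-2\theta$ is the stated equation for $h$. Stirling's formula for $v!$ now gives~\eqref{eq:conj}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

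\subsection{Other works on large genus asymptotics}

Besides~\cite{EFLW}, several works are close to parts of our argument.
\begin{itemize}
\item Wang et al.~\cite{WP} obtain large genus expansions of Weil--Petersson volumes, uniformly in the number of cusps. Their recursion and their normalisation are different from ours. However, they also estimate a generating function at positive weights first, and then apply Gaussian and Poisson local limit theorems.
\item Aggarwal~\cite{Agg} uses random walks for the asymptotics of intersection numbers. Uniform results for these numbers appear in~\cite{GYZ}.
\item Linearising around the planar solution is the usual way to predict instanton corrections in matrix models; see~\cite{Mar}. Lemma~\ref{lem:switch} is a form of the Bernoulli part technique for local limit theorems~\cite{McD}.
\end{itemize}

\subsection{Generality of the method and outlook}

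The check in Section~\ref{sec:walk} uses mainly three features: the recurrence has positive coefficients, its planar series is algebraic, and the weighted count is accessible for fixed weights. We expect it to apply to bipartite maps, but have not carried this out. Theorem~\ref{thm:weighted} has an explicit error term, whereas our coefficient extraction gives none. Finding the rate of convergence in Theorem~\ref{thm:main} remains open.

\appendix

\section{Facts about $z$, $P$ and $Q$}\label{app:facts}

\begin{proof}[Proof of Lemma~\ref{lem:facts}]
(i) Clearly $z$ decreases with $m$. The rest follows from~\eqref{eq:A} and $\delta=2\Delta/(1+\Delta+12\Pi/\Delta)$.

(ii) We have $(x-y)z=R(P-Q)$, and $Q/P\leq y/x$ when $Q\geq P$. So $Q\leq2P$. As $R>\frac12$, this gives $R-Q>\frac16$, hence $xz\asymp P$. From $U-2Q=2R-1>2\sqrt{PQ}\geq\sqrt2\,Q$ we get $U\asymp U-Q\asymp U-2Q$, hence $yz=Q(U-Q)\asymp QU$. Next, $1-\Delta=4(PQ+QR+RP)\asymp P$, so $\Delta+P\asymp1$. Therefore
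\[
W:=\mu\Delta=\Delta(1+\Delta)+12\Pi\asymp\Delta+PQ\asymp\Delta+Q\asymp U^2,\qquad
1-\delta=\frac{\Delta(1-\Delta)+12\Pi}W\asymp P .
\]
At fixed $z$, we have $y\partial_yP=2Pyz/\Delta$ and $y\partial_y(PQ)=PUyz/\Delta$. We differentiate $\Delta=4m^2z^2$ at fixed $m$, and use $12\Pi=3P(U^2-\Delta)$. This gives
\begin{equation}\label{eq:Dy}
\kappa=\frac{4yz\,(\Delta+3PU)}W,\qquad D_yP=\frac{2Pyz}\Delta-\kappa\dot P=-\frac{2P^2yz\,(1+3U)}W .
\end{equation}
Since $\Delta+3PU\asymp U$, we get $\kappa\asymp Q$. Finally, $mP\asymp x\sqrt\Delta$. If $\delta\leq\frac12$, then $N\asymp G\leq m\asymp mP\lesssim x$. If $\delta\geq\frac12$, then $\Delta\geq\frac14$ and $G\geq N\asymp mP\asymp x$.

(iii) Consider the quotients of two polynomials in the bounded quantities $P$, $Q/P$ and $Q/U^2$ whose denominator is bounded away from zero. They form an algebra $\mathcal R$ of bounded functions. It contains $\Delta/U^2=1-4RQ/U^2$. By (ii), the following are invertible elements of $\mathcal R$:
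\[
R,\quad R+\Delta,\quad \frac W{U^2},\quad \frac{U-Q}U,\quad \frac{U-2Q}U,\quad \frac{1-\delta}P,\quad \frac\kappa Q .
\]
We have $D_m\log F=-(1-2F+\Delta)\Delta/W$ for $F\in\{P,Q\}$, as well as $D_m\log\Delta=2-2\delta$ and $D_y\log\Delta=-2\kappa$. From $yz=Q(U-Q)$ we get
\[
D_y\log Q=\frac{(U-Q)(1-\kappa)-D_yU}{U-2Q}.
\]
With~\eqref{eq:Dy}, these formulas show that $D_m$ and $D_y$ send the logarithms of $z,P,U,Q,\Delta$ into $\mathcal R$. The same holds for $D_0$, since $D_0=-D_m$ on functions that are homogeneous of degree zero, such as $mz,P,Q$. Hence $\mathcal R$ is stable under the three operators. So $z,P,Q,U,\Delta$ and all invertible elements of $\mathcal R$ are tame, and the listed functions are products of powers of these. The same formulas show that $D_y$ sends $\log z$, $\log P$, $\log(Q/y)$, $\log R$ and $\log\mu$ to $O(Q/\Delta)$. This gives the claim on $J$.

(iv) We have $\partial_m\bar f=D_y\partial_m\Phi=\kappa$ and $\partial_m(x\alpha+y\beta)=-D_0\log z=1-\delta$. Moreover $\alpha,\beta\to0$ as $m\to0$. This gives the two integrals, and the size estimates follow from (i)--(iii). By (iii), $D\kappa=O(\kappa)$ and $D\delta=O(\min(\delta,1-\delta))=O(\eps)$. We conclude by differentiating under the integral sign.
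\end{proof}

Eliminating one unknown from~\eqref{eq:PQ} shows that the series $P,Q$ satisfy polynomial equations of degree bounded independently of $x,y$. We exploit this through the next lemma.

\begin{lemma}\label{lem:BV}
Let $F(w)=\sum F_kw^k$ converge absolutely on $|w|=r$ and satisfy $\mathcal P(w,F)=0$, where $\mathcal P$ is a nonzero polynomial of degree at most $d$. The circle splits into at most $C(d)$ arcs on which $\operatorname{Re}F$, $\operatorname{Im}F$ and $|F|$ are monotone. Consequently $k|F_k|r^k\leq C(d)\max_{|w|=r}|F|$.
\end{lemma}

\begin{proof}
We may take $\mathcal P$ irreducible, so that $\mathcal P(w,\cdot)$ never vanishes identically. The graph of each of the three functions then lies in a semialgebraic set of bounded complexity with finite fibres. Apply the cell decomposition and monotonicity theorems, which are uniform in semialgebraic families~\cite[Chapter~3]{vdD}. They split the circle into boundedly many arcs, above each of which this set is a disjoint union of graphs of continuous monotone functions. By continuity, our function follows one of these graphs. So the total variation of $F$ is at most $C(d)\max|F|$, and we integrate by parts in Cauchy's formula.
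\end{proof}

\section{Proof of Propositions~\ref{prop:prob} and~\ref{prop:ends}(a)}\label{app:prob}

Since $z\partial_z=-\delta^{-1}D_m$ and $\dot A$ is tame, we have $\ddot A\lesssim\dot A/\delta\lesssim\mu/\delta$. We first bound the non-planar parts.

\begin{lemma}\label{lem:major}
Fix $\theta\in(0,1)$. If $G(m)$ is large enough, then, with $z=z(m)$ and constants depending on $\theta$,
\[
\sum_{k\leq\theta m}d_kz^k+\max_{k\leq\theta m}kd_kz^k\lesssim\frac{\dot A}{mG}\lesssim\frac\mu{mG}.
\]
\end{lemma}

\begin{proof}
The $a_k$ satisfy~\eqref{eq:rec} without its middle term. Subtracting, we get for $k\leq\theta m$
\[
d_k\leq4(x+y)d_{k-1}+4\theta^2m^2d_{k-2}+4(k-2)^2a_{k-2}+12\sum_ia_id_{k-i}+6\sum_id_id_{k-i}.
\]
Put $\Delta_\theta(w)=1-4(x+y)w-12A(w)-4\theta^2m^2w^2$. By induction $d_k\leq[w^k]B$, where $B$ solves $\Delta_\theta B=4w^2\ddot A(w)+6B^2$. In terms of the Catalan series,
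\[
B(w)=\frac{4w^2\ddot A(w)}{\Delta_\theta(w)}\,\mathrm{Cat}\Big(\frac{24w^2\ddot A(w)}{\Delta_\theta(w)^2}\Big).
\]
At $w=z$ we have $\Delta_\theta=(1-\theta^2)\Delta$ and $4z^2=\Delta/m^2$. So the argument of $\mathrm{Cat}$ is $O(\ddot A/(m^2\Delta))=O(G^{-2})$. Thus $B$, which has nonnegative coefficients, converges at $z$, and $B(z)\lesssim\ddot A/m^2\lesssim\dot A/(mG)$. Lemma~\ref{lem:BV} applied to $B$ bounds the maximum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prob}]
Let $\log\bar z$ be the mean of $\log z$ on $[m/2,m]$. Since $z$ decreases and $J$ is tame, $z\leq\bar z$ and $\Omega_{m-k}/\Omega_m\lesssim\bar z^k$ for $k\leq m/2$. On this interval $-\partial_m\log z\asymp\delta/m$. So there is an absolute constant $\theta_*\in(\frac12,1)$ such that $\bar z\leq z(\theta_*m)e^{-2c\delta}$. Put $\bar p_k=p_k(\bar z/z)^k$, so that $p_k\leq\bar p_k\lesssim p_k(\theta_*m)e^{-2c\delta k}$. Using $\mu(\theta_*m)\asymp\mu$ and Lemma~\ref{lem:major} at $\theta_*m$, we obtain for each fixed $r\geq0$
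\begin{equation}\label{eq:moments}
\sum_kk^{r+1}e^{c\delta k}\bar p_k\lesssim\mu\delta^{-r},\qquad
\sum_{k\leq m/2}k^re^{c\delta k}d_k\bar z^k\lesssim\delta^{-r}\frac\mu{mG}.
\end{equation}
As $\rho_{m,k}\lesssim\bar p_k+d_k\bar z^k$, the third estimate of the proposition follows.

For $k<m/2$, Taylor's formula gives $\Omega_{m-k}/\Omega_m=z^ke^{\omega_k}$, where
\[
\omega_k=\frac{\delta k^2}{2m}-\frac km\,D_m\log J+O\Big(\frac{k^2+\delta k^3}{m^2}\Big).
\]
Since $(2m-5)(2m-6)=4m^2-22m+30$, we have
\[
\rho_{m,k}=c_m\Big(p_k-\Big(\frac{11}{2m}+O(m^{-2})\Big)\Delta\one_{k=2}\Big)e^{\omega_k}+O(d_k\bar z^k).
\]
Here $|\omega_k|\lesssim(k+\delta k^2)/m$ and $p_k\max(1,e^{\omega_k})\lesssim\bar p_k$. In the sums below, the terms $k\geq m/2$ contribute $O\big(m^{-2}\sum_k(1+\delta k)^2k^2\bar p_k+\mu/(mG)\big)=O(\mu/(mG))$. The second estimate now follows from $|e^\omega-1|\leq|\omega|\max(1,e^\omega)$ and~\eqref{eq:moments}.

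In the same way, $|e^\omega-1-\omega|\leq\omega^2\max(1,e^\omega)$ gives, with $\mu_2=\sum k^2p_k$,
\[
\sum_k\rho_{m,k}=1+\frac1m\Big[-\frac12-\frac{11}2\Delta+\frac{\delta\mu_2}2-\mu D_m\log J\Big]+O\Big(\frac\mu{mG}\Big).
\]
From $D_mp_k=2\Delta\one_{k=2}-\delta kp_k$ we get $D_m\mu=4\Delta-\delta\mu_2$. Also $\mu D_m\log z=-2\Delta$, and $\mu D_m\log\Pi=-(1+3\Delta)$ by~\eqref{eq:A}. Hence
\[
\mu D_m\log J=-2\Delta-\tfrac12(1+3\Delta)-\tfrac12(4\Delta-\delta\mu_2),
\]
and the bracket vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ends}(a)]
Constants may depend on $G_0$, and quantities without an argument are evaluated at $m=2m_0$. Let $m_0/2\leq j\leq m_0$. Lemma~\ref{lem:BV} applied to the series $\dot A$ gives $j^2a_jz^j\lesssim\dot A$. With Lemma~\ref{lem:major}, we get $b_jz^j\lesssim\dot A/m^2\asymp\Pi/(m^2\Delta)$.

On the other hand, $e^{\Phi(j)}z^j=(z/z(j))^je^{-2\bar g(j)}\geq e^{-CG_0}$ and $J(j)\asymp\frac\Delta m\sqrt{\Pi/W}$. Since $G=2m\Delta^2/W$ and $S(t)\asymp\min(1,\sqrt t)$,
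\[
q_j\lesssim\frac{\sqrt{\Pi/W}}{\min(1,\sqrt y)} .
\]
This is bounded, because $\Pi/W\leq\frac1{12}$ and $\Pi/W\leq Q/\Delta\leq2mQ/G\lesssim y$.
\end{proof}

\section{Proof of Proposition~\ref{prop:mix}}\label{app:mix}

Let $p(w)=\sum p_kw^k$ and
\[
F(w)=\frac1{1-p(w)}-\frac1{\mu(1-w)}=\sum_k\Big(u_k-\frac1\mu\Big)w^k .
\]
This function is algebraic of bounded degree. It is analytic on the closed unit disc, since $z<z_c$ and $p_1>0$. By Lemma~\ref{lem:BV}, it suffices to prove $|F(e^{\ii\vartheta})|\lesssim1/(\mu\eps)$ for $0<\vartheta\leq\pi$.

Put $\varphi(\vartheta)=1-p(e^{\ii\vartheta})$. The second moment bound gives $\varphi(\vartheta)=\mu(1-e^{\ii\vartheta})+O(\mu\vartheta^2/\delta)$. So for $\vartheta\leq\vartheta_0:=c\delta$, with $c$ small, we have $|\varphi(\vartheta)|\asymp\mu\vartheta$ and $|F|\lesssim1/(\mu\delta)$. It remains to show that $|\varphi|\gtrsim\mu\eps$ on $[\vartheta_0,\pi]$.

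The even function $\|\vartheta\|=|\varphi(\vartheta)|^{1/2}$ is subadditive. Indeed,
\[
\varphi(\vartheta+\vartheta')=\varphi(\vartheta)+\varphi(\vartheta')-\sum_kp_k(1-e^{\ii k\vartheta})(1-e^{\ii k\vartheta'}),
\]
and the last sum has modulus at most $2\|\vartheta\|\,\|\vartheta'\|$ by the Cauchy--Schwarz inequality.

Let $I$ be a large integer. Suppose that $\vartheta_0\leq\vartheta\leq\pi/I$ and $\|\vartheta\|<\|\vartheta_0/2\|/(3I)$. For $0\leq j\leq I$ we then have
\[
\|j\vartheta\|<\tfrac13\|\vartheta_0/2\|\qquad\text{and}\qquad\|j\vartheta+\vartheta_0/2\|>\tfrac23\|\vartheta_0/2\| .
\]
These points interlace, so $|\varphi|$ needs at least $2I$ intervals of monotonicity on $[0,\pi]$. This contradicts Lemma~\ref{lem:BV} once $I$ exceeds an absolute constant. Hence $|\varphi|\gtrsim|\varphi(\vartheta_0/2)|\asymp\mu\delta$ on $[\vartheta_0,\pi/I]$. Finally, for $\vartheta\geq\pi/I$,
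\[
|\varphi(\vartheta)|\geq p_1(1-\cos\vartheta)\gtrsim P\gtrsim2\Delta(1-\delta)=\mu\eps .
\]
This completes the proof. \qed

\section{Proof of Proposition~\ref{prop:fourier} for $m\leq2m_*$}\label{app:faces}

We must show that $|\chi_m|\lesssim e^{-c\bar f\psi^2}$. Here $Q\gtrsim\Delta$. By Lemma~\ref{lem:facts}, $U^2\asymp Q$, $P\asymp1$ and $y/x\asymp Q^{3/2}$. Also $y\gtrsim mQ\gtrsim G$, so $y\geq1$. Put $\ell=(x/y)^{2/3}\geq1$; then $m/\ell\asymp mQ\lesssim\bar f$. The idea is that rotating $y$ has the same effect as decreasing its modulus.

\paragraph{Small maps.} The monomials~\eqref{eq:tree} satisfy $t_j=4xc_jt_{j-1}$, and $\sum_it_it_{j-i}\asymp\sqrt j\,\ell^{-3/2}t_j$ for $j\geq4$. By~\eqref{eq:rec} and $x^{-2}\leq\ell^{-3}$, the ratio $r_j=b_j/t_j$ increases from $r_2=1$, and
\[
r_j-r_{j-1}\lesssim\big(j^2\ell^{-3}+\sqrt j\,\ell^{-3/2}\big)r_{j-1}^2 .
\]
So there is a constant $\eta_0>0$ such that $b_j\asymp t_j$ for $j\leq\max(8,4\eta_0\ell)$. The same holds for $b_j(x,ey)$. By log-convexity in $\log y$, for these $j$ and $0\leq\nu\leq1$,
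\begin{equation}\label{eq:small}
b_j\leq e^{C\nu}b'_j,\qquad\text{where } b'_j=b_j(x,ye^{-\nu}).
\end{equation}
The same recurrence shows that, for $j\geq3$, planar maps with two faces contribute $\gtrsim(j/\ell)^{3/2}t_j$ to $b_j$.

Let $\eta\leq\eta_0$ be a small constant to be chosen at the end; the other constants will not depend on it. Put $k_0=2+\lfloor\eta\ell\rfloor$, so that the estimates above hold for $j\leq2k_0$. For $k_0<j\leq2k_0$, comparing planar maps with one and two faces gives $|\chi_j|\leq1-c\eta^{3/2}\psi^2$.

\paragraph{Induction.} Set $\nu=c_1\eta^{3/2}\psi^2$ and $\lambda=(1-C_1\nu\sqrt\eta/\ell)^{-1}$, where $C_1$ is a large constant and $c_1$ is then taken small. We claim that
\begin{equation}\label{eq:claim}
b_j|\chi_j|\leq\lambda^jb'_j\qquad\text{for all } j>k_0 .
\end{equation}
For $j\leq2k_0$ this follows from~\eqref{eq:small} and the bound on $|\chi_j|$.

Let $j>2k_0$. The numbers $b_j\chi_j$ satisfy~\eqref{eq:rec} with $x+ye^{\ii\psi}$ in place of $x+y$, and with a factor $e^{\ii\phi}$ in the middle term. We have $j-2>k_0$, and in each product at most one index is at most $k_0$. We use~\eqref{eq:small} for such an index, and the induction hypothesis for the others. Comparing with the recurrence for $b'_j$, it suffices to prove
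\begin{equation}\label{eq:suff}
\frac4\lambda\,|x+ye^{\ii\psi}|\,b'_{j-1}+C\nu\sum_{k\leq k_0}b'_kb'_{j-k}\leq4(x+ye^{-\nu})\,b'_{j-1}.
\end{equation}
Iterating $b'_i\geq4xc_ib'_{i-1}$ gives $(4x)^{k-1}b'_{j-k}\lesssim b'_{j-1}$ for $k\leq j/2$. By~\eqref{eq:tree}, the sum in~\eqref{eq:suff} is therefore
\[
\lesssim y\sqrt{k_0}\,b'_{j-1}\lesssim(y+x\sqrt\eta/\ell)\,b'_{j-1}.
\]
Moreover $|x+ye^{\ii\psi}|\leq x+y(1-c\psi^2)$. So the part of the excess proportional to $x$ is absorbed by $1/\lambda$ if $C_1$ is large, and the part proportional to $y$ is absorbed by $c\psi^2y$ if $c_1$ is small. This proves~\eqref{eq:suff}, hence~\eqref{eq:claim}.

\paragraph{End of the proof.} If $m\leq k_0$, then $\bar f=y\beta\lesssim y\sqrt{\Delta/Q}\asymp mQ\lesssim1$, and there is nothing to prove. Otherwise, Theorem~\ref{thm:weighted} and $D_y\Phi=\bar f$ give $b'_m/b_m\lesssim e^{-c\nu\bar f}$. By~\eqref{eq:claim},
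\[
|\chi_m|\lesssim\exp\big(C\nu\sqrt\eta\,m/\ell-c\nu\bar f\big).
\]
Since $m/\ell\lesssim\bar f$, a small enough constant $\eta$ gives $|\chi_m|\lesssim e^{-c'\bar f\psi^2}$. \qed

\end{document}
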